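# An infinite finitely presented semigroup in which every square is zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivanov-Pogodaev and Kanel-Belov constructed an infinite finitely presented semigroup with the identity $x^9=0$. They used a colouring of square complexes that is deterministic outside a list of exceptional patterns. We lower the exponent to the optimal value $2$ and construct complexes whose colouring is deterministic without exceptions. Three generators suffice for $x^2=0$, and two for $x^3=0$. More generally, an identity $w=0$ holds in some infinite finitely presented semigroup if and only if the word $w$ is avoidable.

## 1. Introduction

### Previous results

Thue's square-free and cube-free words give infinite semigroups with three generators and $x^2=0$, and with two generators and $x^3=0$ [13, 12]. More generally, a word $w$ is *avoidable* if, over some finite alphabet, infinitely many words have no factor $h(w)$ with $h$ a non-erasing morphism. Bean, Ehrenfeucht and McNulty [1] and Zimin [14] characterized these words. Each gives an infinite finitely generated semigroup with the identity $w=0$. All these constructions use infinitely many defining relations.

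Shevrin and Sapir asked whether an infinite nilsemigroup can be finitely presented (see [11, Problem 3.8]). Ivanov-Pogodaev and Kanel-Belov [6–9] constructed one with the identity $x^9=0$. To my knowledge, $9$ is the best exponent obtained so far. Their presentation has at most $7\cdot10^{36}$ generators and $3\cdot10^{147}$ relations.

Their semigroup consists of codes of paths in a family of square complexes. The main theorem of [8] says that the code of a path along two sides of a square determines the code along the other two sides, unless the path is a "dead pattern". Ivanov-Pogodaev [5] later proved a weak form of determinism, again with exceptions, for general planar substitution complexes. Fully deterministic aperiodic tilings of the plane were constructed by Kari and Papasoglu [10], but these do not by themselves give a nilsemigroup.

### New results

Call a presentation *deterministic quadratic* if each relation has the form $ab=cd$ or $ab=0$, with $a,b,c,d$ generators, and no two-letter word occurs more than once in the list of relations.

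**Theorem A.** *For every odd $N\ge7$ there is an infinite semigroup $S_N$ of polynomial growth, with a deterministic quadratic presentation on $204^2N$ generators, such that for all words $U,V$ with $U$ nonempty,*
$$UVU\ne0\quad\Longrightarrow\quad |UV|\ge N+\tfrac N6|U|.$$
*In particular, $S_7$ satisfies $x^2=0$. It has $291312$ generators and fewer than $10^{11}$ relations.*

**Theorem B.** *The semigroup $S_{6n+1}$ satisfies $w=0$ for every avoidable word $w$ in at most $n$ variables. Consequently, a set of identities $w=0$ in finitely many variables holds in some infinite finitely presented semigroup if and only if all the words $w$ are avoidable.*

**Theorem C.** *There are infinite finitely presented semigroups with three generators and the identity $x^2=0$, and with two generators and the identity $x^3=0$. Both numbers of generators are minimal.*

For the geometric statement, a *directed square complex* is a directed graph with squares attached along pairs of paths $x\to y\to z$ and $x\to y'\to z$ on four distinct vertices. Suppose the vertices of a family of such complexes are coloured. The *code* of an edge is the ordered pair of colours of its ends. The *path semigroup* of the family is generated by the codes of edges, with two kinds of relations:

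- The two directed boundary paths of a square have equal codes.
- A two-letter word that is not the code of a directed path is zero.

**Theorem D.** *There is a family of finite directed square complexes, with vertices coloured in fewer than $4\cdot10^8$ colours, such that:*

1. *the colours of any three corners of any square determine the colour of the fourth;*
2. *the path semigroup is infinite and satisfies $x^2=0$, and its nonzero words are exactly the codes of directed paths.*

These complexes replace those of [7, 8]. Uniform ellipticity, which is central there, is neither used nor claimed here.

### Method

We construct a semigroup $S$ and a substitution $\varphi$ that doubles lengths, with $\varphi(W)=0$ if and only if $W=0$. Apart from three letters at each end, every nonzero word equals a word $\varphi(W)$. The first property makes $S$ infinite, and the two together let us halve the period of a repetition.

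Enforcing a hierarchy by self-simulation is an idea of Gács [4], applied to tilings by Durand, Romashchenko and Shen [3]. Our "long blocks" play the role of the pasted tiles of [6, 7]. We need no universal machine, because a count closes the self-reference. The relations fall into nine classes, five of which perform tests, and pairs chosen from five tests can distinguish $\binom52\ge9$ classes.

The only external result used is the existence of square-free morphisms, in Section 6.

### Conventions

Presentations are in the class of semigroups with zero. Our semigroups are nil, so zero is a power of a generator. They are therefore also finitely presented as ordinary semigroups on the same generators.

A *move* applies a defining relation between two words, in either direction. A relation $U=0$ is a *zero relation*. Two nonzero words are equal exactly when they are connected by moves. We repeatedly use the following immediate fact.

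> **(Z)** If a set of words is closed under moves, and none of its members contains the left side of a zero relation, then all its members are nonzero.

## 2. The presentation

### The control graph

Take 50 symbols, called *nodes*:
$$B_j,\ R_j,\ \bar P_j,\ \bar Q_j\quad(1\le j\le8),\qquad P_j,\ Q_j\quad(1\le j\le9).$$
The directed graph $\Gamma$ has as vertices the nodes and three further vertices $o,o^-,o^+$. Its edges are
$$\mathsf a:o\to o^-,\qquad \mathsf b:o^-\to o,\qquad \mathsf c:o\to o^+,\qquad \mathsf d:o^+\to o,$$
and, for each node $q$,
$$q_0^-,q_1^-:o^-\to q,\qquad q_0^+,q_1^+:q\to o^+.$$
Let $E$ be the set of these $204$ edges. The four paths $q^{ik}=q_i^-q_k^+$, with $i,k\in\{0,1\}$, are the *ports* of $q$.

The graph is bipartite, with $\{o^-,o^+\}$ as one part. Every path with three edges meets $o$. The paths from $o$ to its next occurrence are
$$\mathsf{ab},\qquad \mathsf{cd},\qquad \mathsf a\,q^{ik}\,\mathsf d. \tag{1}$$

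### Instructions

Take eight symbols, called *gates*:
$$(g_1,\dots,g_8)=(I,X,F,T_1,T_2,T_3,T_4,T_5).$$
For now they are only names. Fix nine distinct two-element subsets $\{\alpha_j,\beta_j\}$ of $\{1,\dots,5\}$, for $1\le j\le9$.

The following table gives each node $q$ two gates $\lambda_q,\rho_q$ and, unless $q=B_1$, a *parent port* $\pi(q)$.

| $q$ | range of $j$ | $\pi(q)$ | $\lambda_q$ | $\rho_q$ |
|---|---|---|---|---|
| $B_1$ | | none | $I$ | $I$ |
| $B_j$ | $2,\dots,8$ | $B_{j-1}^{11}$ | $I$ | $I$ |
| $P_j$ | $1,\dots,8$ | $B_j^{10}$ | $T_{\alpha_j}$ | $I$ |
| $P_9$ | | $B_8^{11}$ | $T_{\alpha_9}$ | $I$ |
| $Q_j$ | $1,\dots,9$ | $P_j^{11}$ | $T_{\beta_j}$ | $I$ |
| $R_j$ | $1,\dots,8$ | $B_j^{01}$ | $F$ | $g_j$ |
| $\bar P_j$ | $1,\dots,8$ | $R_j^{11}$ | $T_{\alpha_j}$ | $I$ |
| $\bar Q_j$ | $1,\dots,8$ | $\bar P_j^{11}$ | $T_{\beta_j}$ | $I$ |

Thus the nodes form a tree with root $B_1$. An *instruction* is one of the following 159 expressions $u\xrightarrow{g}u'$, where $u,u'\in E^2$.

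- **(I1)** $\mathsf{cd}\xrightarrow{I}\mathsf{ab}$ and $B_1^{00}\xrightarrow{X}\mathsf{bc}$.
- **(I2)** $\mathsf a\,q_1^-\xrightarrow{\lambda_q}\mathsf a\,q_0^-$ and $q_1^+\mathsf d\xrightarrow{\rho_q}q_0^+\mathsf d$, for every node $q$.
- **(I3)** $q^{00}\xrightarrow{I}\pi(q)$, for every node $q\ne B_1$.
- **(I4)** $Q_j^{11}\xrightarrow{I}\bar Q_j^{11}$, for $1\le j\le8$.

The two sides of an instruction are paths with the same endpoints. All 318 sides are distinct, and none is $Q_9^{11}$. No left side has $o$ as its middle vertex.

For $j\le8$, let $C_j\subseteq E^2$ be the set of left sides of instructions labelled $g_j$. Let $C_9$ consist of $Q_9^{11}$ and all pairs of edges that are not paths. These nine classes are pairwise disjoint.

### Gates and relations

Now interpret each gate as an injective partial map from $E^2$ to $E^2$.

- $I$ is the identity.
- $X(ef)=fe$.
- $F$ sends the left side of each instruction to its right side, and is undefined elsewhere.
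- $T_s$ is the identity on the union of those $C_j$ with $s\in\{\alpha_j,\beta_j\}$, and is undefined elsewhere.

There is no circularity, since the instructions and classes involve only the names of gates. Because the nine subsets are distinct and have the same size,
$$T_{\alpha_j}(u)\text{ and }T_{\beta_j}(u)\text{ are both defined}\iff u\in C_j. \tag{2}$$

Let $A=E\times E$, and write its letters as columns $\binom ex$. A word over $A$ is then an array $\binom uv$ with two rows of equal length. Let $S$ be generated by $A$, with the following relations for $u,v\in E^2$:
$$
\begin{aligned}
\binom uv&=\binom{F(u)}{g_j(v)}&&\text{if }u\in C_j,\ j\le8,\text{ and }g_j(v)\text{ is defined},\\
\binom uv&=0&&\text{if }u\in C_j,\ j\le8,\text{ and }g_j(v)\text{ is undefined},\\
\binom uv&=0&&\text{if }u\in C_9.
\end{aligned}\tag{3}
$$
The sides of instructions are distinct and lie outside $C_9$, and the gates are injective. Hence this presentation is deterministic quadratic. The upper row of every nonzero word is a path in $\Gamma$.

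## 3. The semigroup simulates itself

Define a morphism of words by
$$\varphi\binom ex=\binom{\mathsf{ab}}{ex}.$$

A *block* is a word whose upper row is one of the paths (1). A word whose upper row is a path from $o$ to $o$ is uniquely a product of blocks. Write a long block, that is, one of length four, as
$$[\omega;u,v]=\binom{\mathsf a\,\omega\,\mathsf d}{u\,v},\qquad \omega\text{ a port},\quad u,v\in E^2.$$

Define a partial *decoding* $\delta$ on blocks by recursion along the tree:
$$
\begin{aligned}
\delta\binom{\mathsf{ab}}{ex}=\delta\binom{\mathsf{cd}}{ex}&=\binom ex,\\
\delta[B_1^{00};u,v]&=\binom uv,\\
\delta[q^{00};u,v]&=\delta[\pi(q);u,v]&&(q\ne B_1),\\
\delta[q^{ik};u,v]&=\delta[q^{00};\lambda_q^i(u),\rho_q^k(v)]&&(ik\ne00).
\end{aligned}
$$
Here $g^1=g$, and $g^0$ is the identity on all of $E^2$. The decoding is undefined if some required value of a gate is undefined. Extend $\delta$ multiplicatively to products of blocks. It halves lengths, and $\delta(\varphi(W))=W$.

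The nodes $B_j$ carry only identity gates. So the table and (2) give
$$\delta[Q_j^{11};u,v]=\binom uv\quad\text{if }u\in C_j, \tag{4}$$
$$\delta[\bar Q_j^{11};u,v]=\binom{F(u)}{g_j(v)}\quad\text{if }u\in C_j\text{ and }g_j(v)\text{ is defined}. \tag{5}$$
In each formula, the left side is undefined when the condition fails.

**Lemma 1.** *Let $Y$ be a block.*

*(a) Suppose $Y$ contains the left side of a relation coming from (I1)–(I3). If this is a zero relation, then $\delta(Y)$ is undefined. Otherwise, applying it gives a product of blocks $Y'$, and $\delta(Y)$, $\delta(Y')$ are either the same word or both undefined.*

*(b) In $S$ we have $Y=\varphi(\delta(Y))$ if $\delta(Y)$ is defined, and $Y=0$ otherwise.*

*Proof.* (a) For $\mathsf{cd}\to\mathsf{ab}$ and for (I3), this is the definition of $\delta$. The other instruction in (I1) acts by
$$[B_1^{00};ef,xy]\longmapsto\binom{\mathsf{ab}}{ex}\binom{\mathsf{cd}}{fy},$$
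and both words decode to $\binom{ef}{xy}$.

The first instruction in (I2) replaces $[q^{1k};u,v]$ by $[q^{0k};\lambda_q(u),v]$. Both have decoding $\delta[q^{00};\lambda_q(u),\rho_q^k(v)]$. The relation is a zero relation exactly when $\lambda_q(u)$ is undefined, and then $\delta(Y)$ is undefined. The second instruction in (I2) is symmetric.

(b) In a long block, use (I2) to reach the port $q^{00}$ and (I3) to pass to the parent port. Repeat until $B_1^{00}$ is reached, and finish with (I1). A short block needs only (I1). The process ends either with a zero relation or with a word $\varphi(W)$. By (a), $\delta(Y)$ is undefined in the first case and equals $W$ in the second. ∎

**Proposition 2.** *A nonempty product of blocks $Y$ is nonzero in $S$ if and only if $\delta(Y)$ is defined and nonzero in $S$.*

*Proof.* We first check that $\varphi$ respects the relations (3). Let $u\in C_j$. By (4) and Lemma 1(b),
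$$\varphi\binom uv=[Q_j^{11};u,v]\quad\text{in }S.$$
If $j=9$, this is zero because $Q_9^{11}\in C_9$. If $j\le8$, then by (I4) it equals $[\bar Q_j^{11};u,v]$. By (5) and Lemma 1(b), that block equals $\varphi\binom{F(u)}{g_j(v)}$ when $g_j(v)$ is defined, and is zero otherwise.

So $\varphi$ induces an endomorphism of $S$ fixing zero. Together with Lemma 1(b), this proves "only if".

For the converse, let $\mathcal L$ be the set of products of blocks whose decoding is defined and nonzero. We verify (Z).

A move preserves the endpoints of the upper path, so it takes products of blocks to products of blocks. In such a product, any left side of a relation lies within one block. By Lemma 1(a), moves coming from (I1)–(I3) therefore preserve the decoding, in both directions.

A move coming from (I4) exchanges $[Q_j^{11};u,v]$ and $[\bar Q_j^{11};u,v]$. Suppose $Y\in\mathcal L$ contains the first block. Then $u\in C_j$ by (4), and $\binom uv$ is a factor of the nonzero word $\delta(Y)$. By (3), $g_j(v)$ is defined. If $Y$ contains the second block, the same two facts follow from (5). In either case both blocks have defined decodings, and these are the two sides of a relation (3). Thus $\mathcal L$ is closed under moves.

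Finally, no $Y\in\mathcal L$ contains the left side of a zero relation. Those coming from (I1)–(I3) are excluded by Lemma 1(a), and (I4) gives none. The upper row of $Y$ is a path, so the only remaining possibility is a block $[Q_9^{11};u,v]$. By (4), this would put a factor $\binom uv$ with $u\in C_9$ into $\delta(Y)$, making $\delta(Y)$ zero. ∎

**Corollary 3.** *The semigroup $S$ is infinite and has polynomial growth.*

*Proof.* A letter $a$ is nonzero, since no relation applies to it. By Proposition 2, every word $\varphi^k(a)$ is nonzero. These words have different lengths and moves preserve length, so $S$ is infinite.

Cut a nonzero word of length at most $n$ at the first and last visits of its upper row to $o$. By Lemma 1(b) it equals $U_1\varphi(W)U_2$, where $|U_1|,|U_2|\le3$ and $|W|\le n/2$. The three words may be empty. If there is no visit to $o$, take $U_1$ to be the whole word.

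Let $\gamma(n)$ count the nonzero elements of length at most $n$, together with the empty word. Since $\varphi$ is an endomorphism, $\gamma(n)\le C\gamma(\lfloor n/2\rfloor)$ for a constant $C$. Hence $\gamma$ is polynomially bounded. ∎

## 4. Repetitions and the proof of Theorem A

**Lemma 4.** *Let $k\ge0$. If $UVU\ne0$ in $S$ and $|U|>6(2^k-1)$, then $2^{k+1}$ divides $|UV|$.*

*Proof.* For $k=0$ the word $U$ is nonempty, so the upper row of $UV$ is a closed path. Its length is even because $\Gamma$ is bipartite.

Let $k\ge1$. Write $U=U_1YU_2$, where $|U_1|,|U_2|\le3$ and $Y$ is a nonempty product of blocks. Put $Y'=U_2VU_1$. Then $YY'Y$ is a factor of $UVU$, so it is nonzero. In particular $Y'$ is a product of blocks, possibly empty.

By Proposition 2, $\delta(Y)\delta(Y')\delta(Y)$ is defined and nonzero. Also
$$|\delta(Y)|\ge\frac{|U|-6}{2}>6(2^{k-1}-1).$$
By induction, $2^k$ divides $|\delta(Y)\delta(Y')|=|UV|/2$. ∎

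For odd $N\ge7$, define $S_N$ on the alphabet $A_N=A\times\mathbb Z/N$. Call the second coordinate the *counter*. The relations are $(a,t)(b,t')=0$ for $t'\ne t+1$, and, for every $t$, the relations (3) with counters $t,t+1$ attached to each two-letter word.

This presentation is deterministic quadratic. A word is nonzero exactly when its counters are consecutive and its underlying word is nonzero in $S$. A nonzero element is determined by its image in $S$ and its first counter. So $S_N$ is infinite and has polynomial growth.

For $\ell\ge1$, let $m(\ell)$ be the least power of $2$ with $6(m(\ell)-1)\ge\ell$, and put $\mu(\ell)=Nm(\ell)$. Then
$$\mu(\ell)\ge N+N\ell/6. \tag{6}$$
By minimality, $m(\ell)=2^{k+1}$ for some $k\ge0$ with $\ell>6(2^k-1)$.

If $UVU\ne0$ in $S_N$ and $U$ is nonempty, Lemma 4 shows that $m(|U|)$ divides $|UV|$. The counters show that $N$ divides $|UV|$. Since $N$ is odd,
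$$UVU\ne0,\ U\text{ nonempty}\quad\Longrightarrow\quad\mu(|U|)\text{ divides }|UV|. \tag{7}$$

The inequality in Theorem A follows from (6) and (7). It cannot hold with $V$ empty, so $x^2=0$. For $N=7$ there are $291312$ generators and at most $291312^2<10^{11}$ relations. This proves Theorem A. ∎

We record a consequence for later use:
$$UVU=0\text{ in }S_7\quad\text{whenever }U\text{ is nonempty and }|V|\le7. \tag{8}$$

## 5. Proof of Theorem B

Let $N=6n+1$. Take distinct symbols $r_1,\dots,r_{N-1},z_0,z_1,\dots$. For a positive integer $i$ put
$$\kappa(i)=\begin{cases}r_{\,i\bmod N}&\text{if }N\nmid i,\\ z_{\nu(i)}&\text{if }N\mid i,\end{cases}$$
where $\nu(i)$ is the exponent of $2$ in $i$. If $N2^k\nmid i$, then $\kappa(i)$ depends only on $i$ modulo $N2^k$.

Put $Z_k=\kappa(1)\cdots\kappa(N2^k-1)$. These are variants of Zimin's words [14]. The word $Z_0$ has distinct letters, and $Z_{k+1}=Z_kz_kZ_k$, where $z_k$ does not occur in $Z_k$.

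Each $Z_k$ is unavoidable, by the usual induction. This is clear for $Z_0$. Suppose every word of length $L$ over a given finite alphabet contains an image of $Z_k$. Every sufficiently long word contains two equal factors of length $L$ separated by at least one letter, and hence contains an image of $Z_{k+1}$.

Now let $w$ be a word in at most $n$ variables, and suppose $h(w)\ne0$ in $S_N$, where $h$ sends variables to nonempty words. We show that $w$ is unavoidable.

For each variable $y$ of $w$, put $\mu_y=\mu(|h(y)|)$. By (6), $\mu_y>n|h(y)|$. The occurrences of $y$ in $w$ give disjoint copies of $h(y)$ in $h(w)$. By (7), their starting positions are congruent modulo $\mu_y$. Let $M=N2^K$ be the largest $\mu_y$. Every $\mu_y$ divides $M$.

Number the positions of $h(w)$ as $t+1,\dots,t+|h(w)|$, with $0\le t<M$ to be chosen. Call $t$ *bad for $y$* if some position in a copy of $h(y)$ is divisible by $\mu_y$. Since the copies start at congruent positions, the proportion of such $t$ is at most $|h(y)|/\mu_y<1/n$. So some $t$ is bad for no variable. Fix it.

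No position is then divisible by $M$, so all positions lie in $\{1,\dots,M-1\}$. Replace the letter at each position $i$ by $\kappa(i)$. The result is a factor of $Z_K$. By the choice of $t$, all copies of $h(y)$ are replaced by the same word. Thus $Z_K$ contains a non-erasing image of $w$, and $w$ is unavoidable.

This proves the first assertion. Conversely, if a finitely generated semigroup satisfies $w=0$ with $w$ unavoidable, then all sufficiently long words are zero, so the semigroup is finite. ∎

## 6. Proof of Theorem C

We use the following theorem of Bean, Ehrenfeucht and McNulty [1] (see also [2]): *for every finite alphabet there is a non-erasing morphism into the words over three letters that sends square-free words to square-free words.*

### Three generators

Take such a morphism $h$ on $A_7\cup\{\#\}$, with target alphabet $\{t_0,t_1,t_2\}$. It is injective on letters, since otherwise some $h(ab)$ with $a\ne b$ would be a square. After permuting the source letters, we may assume that the *marker* $D=h(\#)$ has the greatest length, $L$, among the images of letters.

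For a word $W=a_1\cdots a_k$ over $A_7$, put
$$\eta(W)=D\,h(a_1)\,D\,h(a_2)\cdots D\,h(a_k)\,D.$$
Let $\mathcal L=\{\eta(W):W\ne0\text{ in }S_7\}$. A nonzero $W$ is square-free, and then so is $\#a_1\#\cdots\#a_k\#$. Hence all words in $\mathcal L$ are square-free.

In a word of $\mathcal L$, the marker occurs only at the displayed places. Indeed, suppose an occurrence starts within the image $h(c)$ of a letter $c$. Since $|h(c)|\le L$, a nonempty suffix of $h(c)$ is a prefix of $D$. Then $h(c\#)$ contains a square, so $c=\#$. Two distinct overlapping occurrences of $D$ would produce a square, so the occurrence is the displayed one.

Let $H_3$ be generated by $t_0,t_1,t_2$, with these relations:

- $\eta(U)=\eta(V)$ for each defining relation $U=V$ of $S_7$;
- $\eta(U)=0$ for each zero relation $U=0$ of $S_7$;
- $Y=0$ for each word $Y$ of length at most $12L$ that is not a factor of a word in $\mathcal L$.

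By the marker property and the bound $|h(a)|\le L$, an occurrence of $\eta(U)$ in $\eta(W)\in\mathcal L$ comes from an occurrence of $U$ in $W$. Hence $\mathcal L$ satisfies (Z). Moves within $\mathcal L$ preserve the number of markers, so $H_3$ is infinite. Also, $W=0$ in $S_7$ implies $\eta(W)=0$ in $H_3$.

Suppose $YY\ne0$ in $H_3$. Every factor of $YY$ of length at most $12L$ occurs in a word of $\mathcal L$. These words are square-free, so $|Y|>6L$.

Every factor of $YY$ of length $3L$ contains a marker. Thus two successive occurrences of the marker in $YY$ lie in a factor of length at most $3L+1$. That factor occurs in $\mathcal L$, so the two occurrences are disjoint and are separated by a word $h(a)$ with $a\in A_7$.

The part of $YY$ from its first marker to its last is therefore $\eta(W)$ for some $W$, and $W\ne0$. The word $Y$ contains at least two markers, so its corresponding part is $\eta(U)$ with $U$ nonempty. At most one marker crosses the midpoint of $YY$. Hence $W=UVU$ with $|V|\le2$, contrary to (8). So $H_3$ satisfies $x^2=0$.

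### Two generators

Put
$$\theta(t_{i_1}\cdots t_{i_k})=a\,b^{i_1}a\,b^{i_2}\cdots a\,b^{i_k}a.$$
Let $H_2$ be generated by $a,b$. Its relations are $b^3=0$, together with $\theta(U)=\theta(V)$ or $\theta(U)=0$ for each defining relation $U=V$ or $U=0$ of $H_3$.

Occurrences of $\theta(U)$ in $\theta(W)$ correspond exactly to occurrences of $U$ in $W$, and $\theta(W)$ never contains $b^3$. Thus $\theta$ induces an injective map $H_3\to H_2$ preserving zero, and $H_2$ is infinite.

Suppose $Y^3\ne0$ in $H_2$. Then $Y^3$ avoids $b^3$, so $Y$ contains $k\ge1$ letters $a$. The part of $Y^3$ from the first $a$ to the last is $\theta(W)$, where $W$ has period $k$ and length $3k-1\ge2k$. So $W$ contains a square and is zero in $H_3$, a contradiction.

Finally, a one-generated nilsemigroup is finite. So is a two-generated semigroup with $x^2=0$, since every binary word of length four contains a square. ∎

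## 7. Proof of Theorem D

### Colours and model squares

Write $\langle x;y,y';z\rangle$ for a square with directed boundary paths $x\to y\to z$ and $x\to y'\to z$.

Take *basic* colours $o_t$ for $t\in\mathbb Z/7$, and $a^-,a^+$ for $a\in A_7$. For each letter $a$ with counter $t$, take the model square
$$\langle o_t;a^-,a^+;o_{t+1}\rangle. \tag{9}$$

For each defining relation $ab=cd$ of $S_7$, with counters $t,t+1$, take seven new colours $x_1,x_2,y_1,y_2,y_3,z_1,z_2$ belonging to that relation alone. Put
$$x_0=a^-,\quad z_0=b^+,\quad x_3=c^-,\quad z_3=d^+,\quad y_0=y_4=o_{t+1}.$$
Take the ten model squares
$$
\begin{gathered}
\langle x_i;y_i,y_{i+1};z_i\rangle\qquad(0\le i\le3),\\
\langle o_t;x_{i-1},x_i;y_i\rangle,\qquad\langle y_i;z_{i-1},z_i;o_{t+2}\rangle\qquad(1\le i\le3).
\end{gathered}\tag{10}
$$
The number of colours is at most
$$7+2\cdot291312+7\cdot(7\cdot159\cdot204^2)<4\cdot10^8.$$

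**Lemma 5.** *Each model square has four distinct colours, and two distinct model squares share at most two colours.*

*Proof.* Among the colours listed for one relation, the only coincidences are $y_0=y_4$ and possibly one of $x_0=x_3$, $z_0=z_3$. The last two cannot both hold, since $ab$ and $cd$ are different words. Inspection of (9) and (10) now gives the first assertion, and the second for two squares of the same relation.

Any other two squares share only basic colours. Two squares (9) share at most two. The only squares (10) with three basic colours are those in the first line with $i=0$ or $i=3$. Their basic colours are $\{a^-,o_{t+1},b^+\}$ and $\{c^-,o_{t+1},d^+\}$.

Such a triple is not contained in a square (9), because its two letters have different counters. It also determines a side of a relation of $S_7$. Since that presentation is deterministic, it determines the square. ∎

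### The semigroup

Let $\Delta$ be the directed graph on the set of colours, without multiple edges, formed by the sides of the model squares. Let $H$ be generated by the edges of $\Delta$, with the following relations:

- The two boundary paths of each model square are equal.
- A pair of edges that is not a path is zero.
- A path $a^-\to o_t\to b^+$ is zero whenever $ab=0$ is a defining relation of $S_7$.

Write paths as sequences of vertices. Every path with three edges meets some $o_t$. A *segment* is a path from one such vertex to the next. The *short* segments are $o_ta^\pm o_{t+1}$. The others are the *long* segments belonging to a relation $ab=cd$:
$$o_t\,x\,y_i\,z\,o_{t+2},\qquad 1\le i\le3,\quad x\in\{x_{i-1},x_i\},\quad z\in\{z_{i-1},z_i\}.$$
Let $\varepsilon$ send these short segments to $a$ and these long segments to $ab$. Extend it multiplicatively to paths made of segments. We claim that for every such path $Y$,
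$$Y\ne0\text{ in }H\iff\varepsilon(Y)\ne0\text{ in }S_7. \tag{11}$$

Put $\psi(a)=o_ta^-o_{t+1}$. The squares (10) connect all long segments of the relation $ab=cd$ to one another and to the two paths
$$o_t\,a^-\,o_{t+1}\,b^+\,o_{t+2},\qquad o_t\,c^-\,o_{t+1}\,d^+\,o_{t+2}.$$
By (9), all of these equal both $\psi(a)\psi(b)$ and $\psi(c)\psi(d)$. If $ab=0$ is a defining relation, then $\psi(a)\psi(b)$ either is not a path or can be changed by (9) to contain a path declared zero. So $\psi$ induces a homomorphism $S_7\to H$ preserving zero, and $Y=\psi(\varepsilon(Y))$ in $H$. This proves the forward implication in (11).

Conversely, a move in a path made of segments either leaves its image under $\varepsilon$ unchanged or changes it by a defining relation of $S_7$. An occurrence of $a^-\to o_t\to b^+$ joins two short segments, and so gives a factor $ab$ in the image. Thus (Z) applies to the paths with nonzero image. This proves (11), and shows that $H$ is infinite.

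Suppose $WW\ne0$ in $H$. Then $W$ is a closed path. Each segment advances the index of $o_t$ by one or two modulo $7$, so $W$ meets at least four such vertices. Cutting at the first and last gives $W=W_1YW_2$, where $Y$ is a nonempty path made of segments and $W_2W_1$ is empty or a single segment. By (11),
$$\varepsilon(Y)\,\varepsilon(W_2W_1)\,\varepsilon(Y)\ne0.$$
The middle factor has length at most two, contrary to (8). So $H$ satisfies $x^2=0$.

### The complexes

Let $H^1$ be $H$ with an identity adjoined. For each nonzero $s\in H$, define a complex $K(s)$ as follows.

- Its vertices are the pairs $(p,p')\in H^1\times H^1$ with $pp'=s$.
- Each factorization $s=p\,e\,p'$, with $e$ an edge of $\Delta$, gives an edge from $(p,ep')$ to $(pe,p')$.
- Each factorization $s=p\,ef\,p'$, where $ef=e'f'$ is the relation of a model square, gives a square attached along the two corresponding paths.

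Colour $(p,p')$ by the vertex of $\Delta$ at which the factorization cuts $s$. Moves preserve lengths and endpoints, so the colour is well defined and $K(s)$ is finite. Every square is coloured as a model square, so Lemma 5 gives assertion 1 of Theorem D.

The code of a directed path in $K(s)$ is a factor of a word representing $s$, and so is nonzero. Conversely, every nonzero word $W$ is the code of a directed path in $K(W)$.

The path semigroup of the family is therefore presented by setting to zero all two-letter words that vanish in $H$, and imposing those relations of model squares whose sides are nonzero. These relations hold in $H$ and imply all its defining relations. So the path semigroup is $H$, which proves assertion 2. ∎
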